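\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Optimality of traveling waves]
{Optimality of traveling waves for the current large deviations
of the weakly asymmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the time averaged current of the exclusion process on a ring
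with a weak external field of arbitrary strength. We prove a large
deviation principle when the size of the ring and the time diverge in
any manner, and we solve the variational problem for the rate function.
For each value of the current the optimal path is a traveling wave, as
conjectured by Bodineau and Derrida. The wave is unique up to
translations, and the conditioned process follows it. We determine
exactly when it is constant and when it moves, which gives the whole
dynamical phase diagram.
\end{abstract}

\maketitle

\section{Introduction}

A diffusive system can sustain an atypical current for a long time in
many ways, and the probability of the fluctuation is determined by the
cheapest one. Consider the exclusion process on a ring of $N$ sites,
with density $m$ and external field $E/N$. The probability that the
empirical density and current follow a path $(\rho,j)$ during the
macroscopic time $T$ is of order $\exp\{-NI^E_T(\rho,j)\}$, where
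\begin{equation}\label{I}
I^E_T(\rho,j)=\frac12\int_0^T\!dt\int_0^1\!dx\,
\frac{[\,j+\frac12\rho_x-\chi(\rho)E\,]^2}{\chi(\rho)}\,,
\qquad \chi(\rho)=\rho(1-\rho).
\end{equation}
The cost $\Phi(J)$ of a mean current $J$ is obtained by minimizing
$I_T^E/T$ over the paths with that mean current and letting $T\to\infty$.

For $E=0$ this picture was established by Bertini, De Sole, Gabrielli,
Jona-Lasinio and Landim \cite{src}, with $N\to\infty$ before
$T\to\infty$. In that case \eqref{I} is convex and $\Phi$ equals the
cost $U$ of the best time independent path, in agreement with the
additivity principle of \cite{bd1}. For $E\ne0$ convexity is lost, and
traveling waves can be cheaper than the constant profile
\cite{bdgjl,bd2}. Bodineau and Derrida \cite{bd2} found that the
constant profile is linearly unstable when
\begin{equation}\label{thr}
J^2<\chi(m)\,[E^2\chi(m)-\pi^2].
\end{equation}
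They proposed, with numerical support, that it is optimal outside this
range and that a traveling wave is optimal inside. As they point out, a
local analysis cannot exclude an earlier transition of first order.

The conjecture is supported by simulations \cite{egh} and by the Bethe
ansatz computation of Simon \cite{sim}, which rests on assumptions about
the limiting distribution of the roots. The best rigorous result we know
is due to Bertini, Gabrielli and Landim \cite{bgl}. They prove the large
deviation principle with an external field, in any dimension and for
both orders of the limits, and express $\Phi$ as an infimum over
stationary laws on paths. They do not determine the minimizers.

In this paper we prove the conjecture for all $E$, $m$ and $J$. We also
prove that the optimal wave is unique, that every nearly optimal path is
close to it most of the time, and that the same is true of the
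conditioned particle system. No relation between $N$ and $T$ is
required. The strict inequality $\Phi<U$, which is the definition of a
dynamical phase transition in \cite{src}, holds precisely when
\eqref{thr} holds, $J\neq0$ and $m\ne1/2$. The results are one
dimensional, and we do not treat the Kipnis--Marchioro--Presutti model.

The proof has two parts. An improvement step from optimal control, due
to Krotov \cite{kro}, shows that nearly optimal paths accumulate on
smooth stationary random solutions of the Hamilton equations associated
with \eqref{I}. These are analogous to Mather's minimizing measures
\cite{mat}. They satisfy two scalar identities, because the cost cannot
be lowered by changing the speed of time or by adding a uniform motion.
We then show that these two identities force a traveling wave.

For the second part we use the integrability of the Hamilton equations,
found by Krajenbrink and Le Doussal \cite{kld}, and averaged Floquet
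exponents in the manner of Johnson and Moser \cite{jm}. A Sturm type
argument shows that the spectral curve has finitely many branch points,
all real. This was suggested by the theory of the real periodic heat
operator \cite{dn,kri}. A trace formula then writes a combination of the
two identities as a sum over the spectral gaps, in which all terms
except at most one are strictly positive. Hence there is at most one
gap. Uniqueness follows from the energy argument used for constrained
equilibrium measures \cite{ds}. A saturated density of this kind appears
for the Bethe roots in \cite{sim}.

\section{Notation and results}

Fix $m\in(0,1)$, integers $K_N$ with $K_N/N\to m$, and a field $E$. By
reflection we assume $E\ge0$. Let $\Sigma_N$ be the set of
configurations $\eta\in\{0,1\}^{\bb Z/N\bb Z}$ with $K_N$ particles.
A particle at $i$ jumps to $i\pm1$ at rate $\frac12N^2e^{\pm E/N}$ if
that site is empty. We write $\bb P^{N}_\eta$, $\bb E^N_\eta$ for the
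law and the expectation of the process started from $\eta$.

Let $\bb T=\bb R/\bb Z$. Let $\mc F$ be the set of measurable functions
$\bb T\to[0,1]$ with the weak topology, and $\mc F_m$ the subset of
those with integral $m$. The empirical density is
$\pi^N_t(x)=\eta_t(\lfloor Nx\rfloor)$. The integrated current $W^N_t$
is $N^{-2}$ times the number of jumps to the right minus the number of
jumps to the left in $[0,t]$. It is the total mass of the measure valued
current of \cite{src}. The net flows through two bonds differ by at most
$N$, so this is the only component which survives a long time average.

Let $\mf A_T$ be the set of paths $(\rho,j)$ such that
$\rho\in C([0,T];\mc F_m)$, $\rho_x$ and $j$ belong to
$L^2([0,T]\times\bb T)$, and $\rho_t+j_x=0$. Subscripts $t,x$ on
macroscopic fields denote derivatives. For a bounded field $F(t,x)$ we
define $I^F_T$ on $\mf A_T$ by \eqref{I} with $F$ in place of $E$ and
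with $0/0=0$.

A \emph{profile} is a smooth function $\varrho:\bb T\to(0,1)$ with
integral $m$. The \emph{traveling wave} $(\varrho,v,J)$ is the path
$\rho(t,x)=\varrho(x-vt)$, $j=J+v(\rho-m)$. Its cost per unit time is
\[
\mc C_J(\varrho,v)=\frac12\int_{\bb T}
\frac{[J+v(\varrho-m)+\frac12\varrho'-\chi(\varrho)E]^2}{\chi(\varrho)}\,dx .
\]
Set
\[
\Psi(J)=\inf_{\varrho,v}\mc C_J(\varrho,v),\qquad
U(J)=\inf_\varrho\mc C_J(\varrho,0).
\]
Below, $N,T\to\infty$ means $\min\{N,T\}\to\infty$. In particular both
iterated limits are covered.

\begin{theorem}\label{t:ldp}
For each closed set $C$ and each open set $O$ of $\bb R$,
\begin{align*}
\varlimsup_{N,T\to\infty}\frac1{NT}\log\max_{\eta\in\Sigma_N}
\bb P^N_\eta\big[W^N_T/T\in C\big]&\le-\inf_C\Psi,\\
\varliminf_{N,T\to\infty}\frac1{NT}\log\min_{\eta\in\Sigma_N}
\bb P^N_\eta\big[W^N_T/T\in O\big]&\ge-\inf_O\Psi .
\end{align*}
\end{theorem}

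Given a profile $\varrho_0$, the variational problem of \cite{src} is
\[
\Phi(J)=\lim_{T\to\infty}\frac1T\inf\Big\{I^E_T(\rho,j):\
(\rho,j)\in\mf A_T,\ \rho(0)=\varrho_0,\ \int_0^Tj\,dt\equiv TJ\Big\}.
\]

\begin{theorem}\label{t:var}
We have $\Phi=\Psi$, and this function is strictly convex and of class
$C^1$. For each $J$ the following holds.
\begin{itemize}
\item[(i)] $\mc C_J$ has a minimizer $(\varrho_J,v_J)$. The profile is
unique up to translations. If it is not constant, $v_J$ is unique.
\item[(ii)] If \eqref{thr} fails, then $\varrho_J\equiv m$ and
$\Psi(J)=[J-E\chi(m)]^2/(2\chi(m))$. If \eqref{thr} holds, then
$\varrho_J$ has least period $1$ and $(\varrho_J')^2$ is a quartic
polynomial in $\varrho_J$.
\item[(iii)] $\Phi(J)<U(J)$ if and only if \eqref{thr} holds, $J\ne0$
and $m\ne1/2$.
\end{itemize}
\end{theorem}

We finally describe the conditioned process. Let $\mc K$ be the set of
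measurable functions $[0,1]\times\bb T\to[0,1]$, which is compact in the
weak topology. Fix a metric $\dist\le1$ for this topology, invariant
under the translations of $\bb T$. For a density path $\rho$, let
$\rho[t]=\rho(t+\cdot,\cdot)\in\mc K$. The \emph{orbit} of a wave is the
set of the functions $\varrho(x-x_0-vt)$ in $\mc K$, with $x_0\in\bb T$.
For an orbit $\mc O$ set
\[
D_T(\rho,\mc O)=\int_0^{T-1}\dist(\rho[t],\mc O)\,dt ,
\]
and let $\mc O_J$ be the orbit of $(\varrho_J,v_J,J)$.

\begin{theorem}\label{t:cond}
For each $J\in\bb R$ and $\epsilon>0$, and all sufficiently small
$\delta>0$,
\[
\varlimsup_{N,T\to\infty}\frac1{NT}\log\max_{\eta\in\Sigma_N}
\bb P^N_\eta\Big[\,D_T(\pi^N,\mc O_J)>\epsilon T\ \Big|\
|W^N_T/T-J|<\delta\,\Big]<0 .
\]
\end{theorem}

\section{Stationary solutions of the Hamilton equations}\label{s:rig}

Fix $L>0$ and $a,b\in(-1,1)$. In this Section we study the system
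\begin{equation}\label{sys}
\begin{aligned}
s_t&=\partial_xj^s,& j^s&=s_x+(1-s^2)\sigma,\\
\sigma_t&=\partial_xj^\sigma,& j^\sigma&=-\sigma_x+(1-\sigma^2)s,
\end{aligned}
\end{equation}
on $\bb R\times(\bb R/L\bb Z)$. In the application $s=1-2\rho$ and
$E\sigma$ is the optimal driving field.

An \emph{ergodic solution} is a probability on smooth solutions of
\eqref{sys} which is invariant and ergodic under the translations in
$(t,x)$. We denote its expectation by $\<\cdot\>$. We require that
$\<s\>=b$, $\<\sigma\>=a$, that $|s|,|\sigma|\le1-c$ for a constant
$c>0$, and that each derivative of $s,\sigma$ is bounded by a constant.
The solution is \emph{critical} if the two numbers
\[
\mc M=\<(\sigma-a)s\>,\qquad \mc A=\<(\sigma-a)j^s\>
\]
vanish. A \emph{wave} is an ergodic solution carried by the translates
of one function of $x-vt$. It is \emph{primitive} if either it has least
period $L$, or it is constant and $(1-a^2)(1-b^2)\le(2\pi/L)^2$.

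\begin{theorem}\label{t:rig}
\begin{itemize}
\item[(i)] Every critical ergodic solution is a wave.
\item[(ii)] Given $L,a,b$, there is at most one primitive critical wave.
\item[(iii)] If this wave is not constant, then $s_x^2$ is a quartic
polynomial in $s$, and $v=0$ if and only if $ab=0$.
\end{itemize}
\end{theorem}

Fix an ergodic solution and let $\mc X$ be its support. It is compact in
the $C^\infty_{\rm loc}$ topology. It is connected, because almost every
orbit is dense in it. We identify functions on $\mc X$ with stationary
random fields.

If $f\,dx+g\,dt$ and $\tilde f\,dx+\tilde g\,dt$ are smooth, bounded,
stationary closed forms, then
\begin{equation}\label{dc}
\<f\tilde g-g\tilde f\>=\<f\>\<\tilde g\>-\<g\>\<\tilde f\> .
\end{equation}
Indeed, the spatial means of $f,\tilde f$ are conserved, hence equal to
$\<f\>,\<\tilde f\>$. Write $f=\<f\>+h_x$, where $h$ has zero spatial
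mean. Then $g-h_t$ does not depend on $x$, and
$\<h_x\tilde g-h_t\tilde f\>=0$ by integration by parts. This proves
\eqref{dc}. In particular
\begin{equation}\label{A2}
\mc A=\<(s-b)j^\sigma\>.
\end{equation}

The system is invariant under the three maps which send $(s,\sigma)$ to
\begin{equation}\label{sym}
(-s,-\sigma)(t,x),\qquad (s,-\sigma)(t,-x),\qquad(\sigma,s)(-t,-x).
\end{equation}
The last one is a macroscopic analogue of the duality in \cite{sch}. By
\eqref{A2} these maps preserve criticality. We may therefore assume, for
the rest of this Section, that
\[
|a|\le b .
\]

\subsection{The Lax pair}

We use a version of the Lax pair of \cite{kld} adapted to the variables
$s,\sigma$. For $\kappa\in\bb C$ let
\[
A=\begin{pmatrix}\kappa&1\\1-\kappa^2&-\kappa\end{pmatrix},\quad
B=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
C=\begin{pmatrix}0&1\\\kappa^2-1&0\end{pmatrix},
\]
and
\begin{gather*}
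\sU=\tfrac12(sA-\sigma B+C)=\frac12
\begin{pmatrix}\kappa s-\sigma&1+s\\(\kappa^2-1)(1-s)&\sigma-\kappa s\end{pmatrix},\\
\sV=-(\kappa+s\sigma)\sU+\tfrac12(s_xA+\sigma_xB).
\end{gather*}
If $X=fA-gB+hC$, $f_1=f-sh$ and $g_1=g-\sigma h$, then
\begin{gather}
X^2=f^2+g^2-2\kappa fg+(\kappa^2-1)h^2,\label{sq}\\
X_x-[\sU,X]=(f_x+\kappa f_1-g_1)A-(g_x+f_1-\kappa g_1)B
+(h_x-sg_1+\sigma f_1)C.\label{com}
\end{gather}
Taking $X=2\sV$ we see that \eqref{sys} reads
$\sU_t=\sV_x-[\sU,\sV]$. Hence the equations $\psi_x=\sU\psi$,
$\psi_t=\sV\psi$ for $\psi=(\psi_1,\psi_2)$ are compatible. Their
solutions satisfy
\[
\psi_t-\psi_{xx}+(\kappa+s\sigma)\psi_x=(\sigma_xB-\sU^2)\psi,\qquad
4\sU^2=\kappa^2-2\kappa s\sigma+s^2+\sigma^2-1 .
\]
Therefore $\phi=e^{-\kappa x/2+\kappa^2t/2}\psi_1$ solves a parabolic
equation with real coefficients:
\begin{equation}\label{heat}
\phi_t=\phi_{xx}-s\sigma\phi_x
+\big[\sigma_x-\tfrac14(s^2+\sigma^2-1)\big]\phi .
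\end{equation}
Set
\[
y=\frac{\psi_2}{\psi_1},\quad
w=\frac{2\phi_x}\phi=(1+s)y-\kappa(1-s)-\sigma,\quad
r=\frac{s_x}{1+s},\quad w_0=2r-s\sigma .
\]
The equation $\psi_x=\sU\psi$ gives the equivalent Riccati equations
\begin{gather}
2y_x=(\kappa^2-1)(1-s)+2(\sigma-\kappa s)y-(1+s)y^2,\label{ry}\\
2\kappa(w-w_0)=2r(w+\sigma)-w^2-2w_x-2\sigma_x+s^2+\sigma^2-1.\label{rw}
\end{gather}

Let $M(\kappa)$ be the monodromy matrix, $\psi(t,x+L)=M\psi(t,x)$. It is
entire in $\kappa$ and continuous on $\bb C\times\mc X$. Moreover
$\det M=1$ and
\begin{equation}\label{lax}
M_x=[\sU,M],\qquad M_t=[\sV,M].
\end{equation}
Thus $\Delta(\kappa)=\frac12\tr M$ is constant on $\mc X$.

\begin{lemma}\label{l:ell}
For real $\kappa$ with $|\kappa|>1$ we have $M_{12}>0$ and $\Delta>1$.
There is $\kappa\in(-1,1)$ such that $|\Delta(\kappa)|<1$.
\end{lemma}

\begin{proof}
For $|\kappa|>1$ the off-diagonal entries of $\sU$ are positive. All the
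entries of $M$ are then positive, and $\det M=1$ gives $\Delta>1$.

For real $\kappa$ regard \eqref{ry} as a periodic flow on the real
projective line. Its rotation number is continuous in $\kappa$. It
vanishes at $\kappa=1$, where $y=0$ is a solution. Suppose that it
vanishes at $\kappa\in(-1,1)$. Then there is a periodic solution which
does not wind. The flow crosses each of the points $0,\infty$ in one
direction only, so this solution avoids them. Dividing \eqref{ry} by $y$
and integrating, we get
\[
2|a-\kappa b|=\frac1L\int_0^L
\Big\{(1+s)|y|+\frac{(1-\kappa^2)(1-s)}{|y|}\Big\}dx
\ge c'\sqrt{1-\kappa^2},
\]
with $c'>0$ independent of $\kappa$. Since $a-\kappa b$ vanishes
somewhere in $[-1,1]$, this fails for some $\kappa\in(-1,1)$. The
rotation number is thus not constant, and takes non-integer values. At
such values $M$ has no real eigenvector, so $|\Delta|<1$.
\end{proof}

Let $\bb H$ be the open upper half plane. A Herglotz function is an
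analytic map $\bb H\to\bb H$.

\begin{lemma}\label{l:her}
There are continuous functions $y_\pm$ on $\bb H\times\mc X$, analytic
in $\kappa$, such that $(1,y_\pm)$ are eigenvectors of $M$ proportional
to solutions $\psi$, and the corresponding functions $w_+$ and $-w_-$
are Herglotz.
\end{lemma}

\begin{proof}
Let $\bb H'=\{\kappa\in\bb H:\Delta^2\neq1\}$. The pairs $(\kappa,z)$
with $\kappa\in\bb H'$ and $z+z^{-1}=2\Delta(\kappa)$ form a two-sheeted
covering $\mc S$ of the connected set $\bb H'$. The eigenline of $M$
with eigenvalue $z$ is spanned by a solution $\psi$, by \eqref{lax}. It
defines a continuous map $w:\mc S\times\mc X\to\bb C\cup\{\infty\}$. Let
$\mc S_\pm$ be the set of points of $\mc S$ at which $\pm w\in\bb H$ on
the whole of $\mc X$.

These sets are disjoint, and open by compactness. At a real point with
$|\Delta|<1$ the two eigenlines are non-real and conjugate. Since
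$\mc X$ is connected, both $\mc S_+$ and $\mc S_-$ are therefore
non-empty. We show that $\mc S_+$ is closed. The proof for $\mc S_-$ is
the same with $\bar\phi$ in place of $\phi$.

At a limit point of $\mc S_+$ we have $\Im(\bar\phi\phi_x)\ge0$ for all
$(t,x)$ and all elements of $\mc X$. Note also that if $w$ is real on an
$x$-interval, then $w=w_0$ there, by the imaginary part of \eqref{rw}.

Suppose that $\phi(t_0,x_0)=0$. Since $\sU_{12}>0$, we can normalize
$\psi$ so that $\phi_x(t_0,x_0)=1$. Write $\phi=\phi_1+i\phi_2$ with
$\phi_1,\phi_2$ real. At time $t_0$ the ratio $\phi_2/\phi_1$ is
nondecreasing near $x_0$ and tends to $0$ at $x_0$. It cannot vanish on
an interval ending at $x_0$, where $w$ would be real and unbounded.
Hence $\phi_2(t_0,x)>0$ for $0<|x-x_0|\le\epsilon$, with $\epsilon$
small. By the strong maximum principle for \eqref{heat},
$\phi_2(t,\cdot)>0$ on $[x_0-\epsilon,x_0+\epsilon]$ for $t$ slightly
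larger than $t_0$. But $\phi_1(t,\cdot)$ still has a zero with positive
slope in this interval, and there
$\Im(\bar\phi\phi_x)=-\phi_2\,\partial_x\phi_1<0$. This is a
contradiction.

So $w$ is finite. By \eqref{heat}, $u=\Im w\ge0$ solves
$u_t=u_{xx}+[(\Re w-s\sigma)u]_x$. If $u(t_0,x_0)=0$, the strong maximum
principle gives $u(t_0,\cdot)\equiv0$, so $w=w_0$ at time $t_0$. Then
$w_0(t_0,\cdot)$ is a real periodic solution of \eqref{rw} for
\emph{every} $\kappa$. Thus $M$ has a real eigenvector for every real
$\kappa$, which contradicts Lemma~\ref{l:ell}. Hence $u>0$.

It follows that $\mc S_\pm$ are the two sheets of a trivial covering.
This defines $w_\pm$ on $\bb H'$. As they take values in a half plane,
their isolated singularities are removable. The remaining properties
extend to these points by Cauchy's formula.
\end{proof}

By Lemma~\ref{l:ell} and reflection, $w_\pm$ extend analytically to
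$\bb C\setminus[-1,1]$. By the Herglotz property,
$w_\pm=c_\pm\kappa+O(1)$ at infinity, with $c_+\ge0$. Equation
\eqref{rw} forces $c_\pm\in\{0,-2\}$ and determines the whole Laurent
series from $c_\pm$. Since $w_+\ne w_-$, we have $c_+=0$ and $c_-=-2$.
Thus, uniformly on $\mc X$,
\begin{equation}\label{asy}
\begin{gathered}
y_+\sim\kappa\,\frac{1-s}{1+s},\qquad y_-\sim-\kappa,\qquad
w_+=w_0+\frac{w_1}\kappa+O(\kappa^{-2}),\\
w_1=\sigma s_x-\tfrac12(1-s^2)(1-\sigma^2)-\partial_x(w_0+\sigma).
\end{gathered}
\end{equation}

\subsection{Bands, gaps and Floquet exponents}

The closure of $\{\xi\in\bb R:|\Delta(\xi)|<1\}$ is a finite union of
disjoint intervals $[e_{2i},e_{2i+1}]$, the \emph{bands}, where
$-1\le e_0<\dots<e_{2n+1}\le1$. The $n$ open intervals between them are
the \emph{gaps}, and $[e_0,e_{2n+1}]$ is the \emph{hull}. Let
$R(\kappa)=\prod_i(\kappa-e_i)$, and let $\sqrt R\sim\kappa^{n+1}$ be
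analytic off the bands. Values on the real axis are limits from
$\bb H$. Define
\[
S=\frac1{y_+-y_-}\begin{pmatrix}-y_+-y_-&2\\-2y_+y_-&y_++y_-\end{pmatrix},
\qquad Q=\sqrt R\,S .
\]
The matrix $S$ has eigenvectors $(1,y_\pm)$ with eigenvalues $\pm1$.

\begin{lemma}\label{l:Q}
$Q$ is a rational function of $\kappa$, real on $\bb R$, which solves
\eqref{lax}. Its finite poles are simple. They lie at real points
outside the bands at which $\Delta^2=1$.
\end{lemma}

\begin{proof}
Let $z_+$ be the eigenvalue of $M$ on $(1,y_+)$. Then
$M-\Delta=(z_+-\Delta)S$ and $(z_+-\Delta)^2=\Delta^2-1$. So the
non-real zeros of $\Delta^2-1$ have even order. The entire function
$(\Delta^2-1)/R$ is nonnegative on $\bb R$. It is therefore the square
of a real entire function $d$, and $Q=(M-\Delta)/d$ for a suitable sign
of $d$. Thus $Q$ is meromorphic, real, and solves \eqref{lax}. It has no
poles in $\bb H$, and it is rational by \eqref{asy}.

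The entries of $S$ are combinations, with real polynomial coefficients,
of the Herglotz functions $-1/(w_+-w_-)$ and
$-(w_+-c)(w_--c)/(w_+-w_-)$, $c=0,1$. For real $\xi$ the limit of
$\epsilon S(\xi+i\epsilon)$ as $\epsilon\downarrow0$ therefore exists
and is purely imaginary. Hence the poles of $Q$ are simple. On the bands
$\sqrt R$ is purely imaginary, so a residue there is both real and
purely imaginary, and vanishes.
\end{proof}

Let $\psi$ be a solution proportional to $(1,y_+)$. For $\kappa\in\bb H$
set
\begin{equation}\label{pO}
\begin{aligned}
p&=2\<\partial_x\log\psi_1\>=2\<\sU_{11}+\sU_{12}y_+\>=\kappa+\<w_+\>,\\
\Omega&=2\<\partial_t\log\psi_1\>=2\<\sV_{11}+\sV_{12}y_+\>\\
&=-\kappa^2+\big\<\tfrac12w_+^2-s\sigma w_+-\tfrac12(s^2+\sigma^2-1)\big\>.
\end{aligned}
\end{equation}
The last identity follows from \eqref{heat}. We have $z_+=e^{Lp/2}$.
Since $|\psi|/|\psi_1|$ is bounded and stationary,
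\begin{equation}\label{re}
\Re p=2\<\partial_x\log|\psi|\>,\qquad \Re\Omega=2\<\partial_t\log|\psi|\>.
\end{equation}
The fields averaged in \eqref{re} are bounded by $\|\sU\|$ and
$\|\sV\|$. They are continuous functions of $\kappa$ and of the line
spanned by $\psi$.

\begin{lemma}\label{l:p}
$\sqrt R\,p'$ and $\sqrt R\,\Omega'$ are real polynomials with leading
terms $\kappa^{n+1}$ and $-2\kappa^{n+2}$. In particular $p,\Omega$ have
continuous boundary values
\[
p=\gamma+i\alpha,\qquad\Omega=\ell+i\omega\qquad\text{on }\bb R .
\]
On the bands $\gamma=\ell=0$. The functions $\alpha,\omega$ are constant
on each gap and vanish outside the hull.
\end{lemma}

\begin{proof}
Both $y_\pm$ solve $y_t=\sV_{21}-2\sV_{11}y-\sV_{12}y^2$.
Differentiating in $\kappa$ we find
\[
\partial_\kappa(\sV_{11}+\sV_{12}y_+)
+\partial_t\frac{\partial_\kappa y_+}{y_+-y_-}
=\tfrac12\tr(S\,\partial_\kappa\sV).
\]
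Hence $\sqrt R\,\Omega'=\<\tr(Q\,\partial_\kappa\sV)\>$, and likewise
$\sqrt R\,p'=\<\tr(Q\,\partial_\kappa\sU)\>$. By Lemma~\ref{l:Q} these
are real meromorphic functions with at most simple poles, which are real
and outside the bands. Such a pole would make $\Re\Omega$ or $\Re p$
locally unbounded, which \eqref{re} excludes. The behavior at infinity
is given by \eqref{asy} and \eqref{pO}.

At a real point with $|\Delta|<1$, the quantity
$\Im(\bar\psi_1\psi_2)=|\psi_1|^2\Im y_+$ is constant in $(t,x)$. So
$\log|\psi_1|$ is bounded and $\gamma=\ell=0$. Finally, $p',\Omega'$ are
real off the bands, and $p,\Omega$ are real outside $[-1,1]$.
\end{proof}

\begin{lemma}\label{l:sign}
There are $\kappa_*\in(e_0,e_{2n+1})$ and $v_*\in\bb R$ with the
following properties, where $\beta=\omega+v_*\alpha$.
\begin{itemize}
\item[(a)] $\alpha>0$ inside the hull and $\alpha$ is maximal at
$\kappa_*$. Moreover $\gamma<0$ to the left of the hull and $\gamma>0$
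to its right.
\item[(b)] On a gap whose closure does not contain $\kappa_*$, we have
$\gamma\beta<0$.
\item[(c)] On a gap whose closure contains $\kappa_*$, we have $\beta=0$
and $\ell+v_*\gamma>0$. If $\gamma$ changes sign in this gap, it is
first negative and then positive.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Theta$ be $p$ or $\Omega+vp$, with $v$ real. Since $\Re\Theta$
vanishes at the endpoints of the $i$-th gap, $\Theta'$ changes sign at a
point $\xi_i$ of this gap. By Lemma~\ref{l:p},
\[
\Theta'=\Pi\,G,\qquad G=\frac{\prod_{i=1}^n(\kappa-\xi_i)}{\sqrt R},
\]
where $\Pi$ is a real polynomial. On the bands $G=-i|G|$, so there
\begin{equation}\label{imT}
(\Im\Theta)'=-\Pi\,|G|.
\end{equation}
In the $i$-th gap $G$ is positive before $\xi_i$ and negative after it.
Hence, if $\Pi$ has no zero in a gap, $\Re\Theta$ has the sign of $\Pi$
in that gap. Also, $G<0$ to the left of the hull and $G>0$ to its right.

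For $\Theta=p$ we have $\Pi=\kappa-\kappa_*$, which defines $\kappa_*$.
Since $\alpha$ vanishes at both ends of the hull, \eqref{imT} shows that
$\kappa_*$ is interior to it, and (a) follows. On a gap which does not
contain $\kappa_*$, $\gamma(\xi)$ has the sign of $\xi-\kappa_*$. On a
gap which contains $\kappa_*$, the successive signs of $\gamma'$ are
$-,+,-$, so those of $\gamma$ are $-,+$.

Now choose $v_*$ so that $\beta(\kappa_*)=0$, and take
$\Theta=\Omega+v_*p$. Then $\Pi$ is quadratic with leading coefficient
$-2$. Since $\beta$ vanishes at both ends of the hull, \eqref{imT} shows
that $\Pi$ has real roots $r_1<r_2$. It also shows that, inside the
hull, $\beta(\xi)>0$ for $\xi\le r_1$ and $\beta(\xi)<0$ for
$\xi\ge r_2$. The zeros of $\beta$ inside the hull thus lie in
$(r_1,r_2)$. On this interval $\beta$ is nonincreasing, and strictly
decreasing on the bands. So $\beta(\xi)$ has the sign of $\kappa_*-\xi$
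on each gap whose closure does not contain $\kappa_*$. This proves (b).
On a gap as in (c) we have $\beta=0$. This gap therefore lies in
$(r_1,r_2)$, where $\Pi>0$, and so $\Re\Theta>0$ on it.
\end{proof}

At $\kappa=\pm1$ the matrix $M$ is upper triangular, with $M_{12}>0$ and
$M_{11}=e^{L(\pm b-a)/2}$. By (a), $p(1)\ge0\ge p(-1)$. Since $|a|\le b$,
the eigenvalue $z_+=e^{Lp/2}$ equals $M_{11}$ at both points. Hence
$y_+=(z_+-M_{11})/M_{12}$ is continuous there, uniformly on $\mc X$, and
\begin{equation}\label{pm1}
y_+(\pm1)=0,\qquad p(\pm1)=\pm b-a,\qquad
\Omega(\pm1)=\pm\<j^s\>-\<j^\sigma\>.
\end{equation}

\subsection{A trace formula}

\begin{proposition}\label{p:tr}
For every ergodic solution and every $v\in\bb R$,
\[
\mc A+v\mc M=-\frac1\pi\int_{\rm gaps}
\frac{\gamma\,(\omega+v\alpha)}{1-\xi^2}\,d\xi .
\]
\end{proposition}

\begin{proof}
Let
\[
k=4(\sU_{12}\sV_{11}-\sU_{11}\sV_{12})=\kappa s_x+[(1+s)\sigma]_x,
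\qquad K(\kappa)=\<k\,y_+\>.
\]
We first claim that, at real points $\xi$ with $\Delta^2\ne1$,
\begin{equation}\label{imK}
\Im K=\gamma\omega-\alpha\ell .
\end{equation}
If $|\Delta|<1$, apply \eqref{dc} to $d\log\psi_1$ and its conjugate.
This gives $\Im K=\Im(p\bar\Omega)$, so both sides of \eqref{imK} vanish.

If $|\Delta|>1$, let $\psi^0$ be a real solution at $\kappa=\xi$ with
multiplier $z_+(\xi)$, and let $u=\log|\psi^0|$. By \eqref{re},
$2\<u_x\>=\gamma(\xi)$ and $2\<u_t\>=\ell(\xi)$. Take
$\kappa=\xi+i\epsilon$ and apply \eqref{dc} to $d\log\psi_1$ and $du$:
\begin{multline*}
p(\kappa)\ell(\xi)-\Omega(\kappa)\gamma(\xi)+K(\kappa)\\
=\big\<4(\sU_{11}u_t-\sV_{11}u_x)
+y_+\,[\,k+4(\sU_{12}u_t-\sV_{12}u_x)\,]\big\>.
\end{multline*}
We have $u_x=-\sU_{11}+O(\tau)$ and $u_t=-\sV_{11}+O(\tau)$, where
$\tau=\epsilon+|\psi^0_1|/|\psi^0|$. So the square bracket is $O(\tau)$.
The eigenline moves by $O(\epsilon)$ between $\xi$ and $\kappa$, whence
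$\tau=O(\epsilon+|y_+|^{-1})$. The Herglotz property gives
$y_+=O(1/\epsilon)$. The field averaged on the right is therefore
bounded uniformly in $\epsilon$. It has a real limit where
$\psi_1^0\ne0$. This holds almost surely, as the zeros of $\psi_1^0$ are
simple in $x$. Dominated convergence proves \eqref{imK}.

Next, $w_+=w_0+\int\nu(d\xi)/(\xi-\kappa)$ for a positive random measure
$\nu$ on $[-1,1]$. By \eqref{pO} and the continuity of $p$,
$\<\nu\>=\pi^{-1}\alpha\,d\xi$. So $K$ is the sum of a real polynomial
and the Cauchy transform of a signed measure dominated by a multiple of
$\alpha\,d\xi$. The density of this measure is $\pi^{-1}\Im K$. Set
$\Xi=p(\Omega+vp)+K$. By \eqref{imK}, $\Im\Xi=2\gamma(\omega+v\alpha)$
almost everywhere on $\bb R$. Hence
\[
\Xi(\kappa)=\sum_{i=0}^3\Xi_i\kappa^i+\frac2\pi\int_{\rm gaps}
\frac{\gamma\,(\omega+v\alpha)}{\xi-\kappa}\,d\xi ,
\]
and therefore
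\begin{equation}\label{odd}
\frac{\Xi(1)-\Xi(-1)}2-\Xi_3-\Xi_1
=-\frac2\pi\int_{\rm gaps}\frac{\gamma\,(\omega+v\alpha)}{1-\xi^2}\,d\xi .
\end{equation}

It remains to compute the left side. By \eqref{pm1},
\[
\tfrac12[\Xi(1)-\Xi(-1)]=-a\<j^s\>-b\<j^\sigma\>-2vab .
\]
By \eqref{asy} and \eqref{pO},
$p=\kappa-\<s\sigma\>+\<w_1\>/\kappa+O(\kappa^{-2})$,
$\Omega=-\kappa^2+\Omega_0+O(\kappa^{-1})$ and $K=K_1\kappa+O(1)$, with
\begin{align*}
\Omega_0&=\big\<2r^2-4rs\sigma+\tfrac32s^2\sigma^2
-\tfrac12(s^2+\sigma^2-1)\big\>,\\
K_1&=\Big\<r(\sigma+w_0)+\frac{1-s}{1+s}\,[(1+s)\sigma]_x\Big\>
=\<2r^2+r\sigma(3-s)\>.
\end{align*}
Thus $\Xi_3=-1$ and $\Xi_1=\Omega_0-\<w_1\>+K_1-2v\<s\sigma\>$. By
stationarity, $0=\<\partial_t\log(1+s)\>=\<r^2+r\sigma(1-s)\>$.
Eliminating $\<r^2\>$ we obtain
\begin{align*}
\Xi_3+\Xi_1&=\<-2\sigma s_x+2s^2\sigma^2-s^2-\sigma^2\>-2v\<s\sigma\>\\
&=-\<\sigma j^s+sj^\sigma\>-2v\<s\sigma\>.
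\end{align*}
By \eqref{A2}, the left side of \eqref{odd} equals $2\mc A+2v\mc M$.
\end{proof}

\subsection{Proof of Theorem \ref{t:rig}}

\begin{proof}[Proof of {\rm (i)}]
Take $v=v_*$ in Proposition~\ref{p:tr}. By Lemma~\ref{l:sign} and
criticality, the closure of every gap contains $\kappa_*$. So $n\le1$.

We show that $Q$ is a polynomial. Suppose that it has a pole at $\xi$
for some element of $\mc X$. Then $\Delta(\xi)^2=1$, so $\gamma(\xi)=0$,
and $\xi$ lies in the gap by Lemma~\ref{l:sign}(a). The residue $Q_*$ is
continuous on $\mc X$ and solves \eqref{lax}. By ergodicity it is almost
surely non-zero. It is nilpotent because $Q^2=R$. Its kernel is spanned
by a solution $\psi$ at $\kappa=\xi$, and $Q_*$ is a constant multiple of
$\psi\otimes(-\psi_2,\psi_1)$, since both solve \eqref{lax}. As
$\kappa\to\xi$ the line spanned by $(1,y_+)$ tends to this kernel. By
\eqref{re} and dominated convergence,
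$\ell(\xi)=\<\partial_t\log\|Q_*\|\>$. The time average of
$\partial_t\log\|Q_*\|$ over $[0,T]$ is bounded, and tends to zero in
probability because $\log\|Q_*\|$ is stationary. So $\ell(\xi)=0$, which
contradicts Lemma~\ref{l:sign}(c).

At $\kappa=\pm1$, $Q$ commutes with the non-scalar upper triangular
matrix $M$, so $Q_{21}(\pm1)=0$. We can thus write $Q=fA-gB+hC$ with
polynomials $f,g,h$, determined by
\[
Q_{12}=f+h,\qquad Q_{21}=(\kappa^2-1)(h-f),\qquad Q_{11}=\kappa f-g.
\]
By \eqref{asy}, $Q_{12}\sim(1+s)\kappa^n$ and
$Q_{21}\sim(1-s)\kappa^{n+2}$. So $h$ is monic of degree $n$ and
$\deg f\le n$.

Let $n=1$. The three coefficients in \eqref{com} vanish for $X=Q$. The
second one shows that $\deg g\le1$, and then that $g_1$ is independent
of $\kappa$. The first one shows the same for $f_1$. The terms of order
$\kappa$ now give $f_1=-s_x$ and $g_1=\sigma_x$. Write
$h=\kappa+s\sigma-v$. By \eqref{sq} the coefficient of $\kappa^3$ in
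$Q^2=R$ is $-2v$, so that $v$ is the constant
\begin{equation}\label{v}
v=\tfrac12(e_0+e_1+e_2+e_3).
\end{equation}
We have shown that $Q=-2(\sV+v\sU)$. The equation $Q_x=[\sU,Q]$ becomes
$\sU_t+v\sU_x=0$. All the elements of $\mc X$ are thus functions of
$x-vt$, and by ergodicity they are translates of each other.

If $n=0$, the same argument applies to $(\kappa-c)Q$ for every real $c$.
It gives $\sU_t+v\sU_x=0$ for every $v$, so the solution is constant.
\end{proof}

\begin{proof}[Proof of {\rm (ii)}]
Consider a primitive critical wave. If it is constant, then $n=0$,
$R=(\kappa-ab)^2-(1-a^2)(1-b^2)$ and $p=\sqrt R$. In this case
$\alpha\le2\pi/L$.

Otherwise $n=1$. The quantities $c_1=j^s+vs$ and $c_2=j^\sigma+v\sigma$
are constant. So the wave solves a polynomial ordinary differential
equation, and is analytic. We have $f=s\kappa+\sigma-c_1$ and
$g=\sigma\kappa+s-c_2$. Hence
\[
Q_{11}=s(\kappa^2-1)-c_1\kappa+c_2,\qquad Q_{12}=(1+s)(\kappa-\mu)
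\]
for a real function $\mu$.

We first show that $R$ determines the wave. It determines $v$ by
\eqref{v}. It determines $c_1,c_2$, because $Q_{11}(\pm1)=\sqrt R(\pm1)$
by \eqref{pm1}. By \eqref{sq} the coefficient of $\kappa^2$ in $R$ is
$2\mc E+v^2-2$, where
$\mc E=c_1\sigma+c_2s-vs\sigma+\frac12(1-s^2)(1-\sigma^2)$. So $R$
determines $\mc E$. From $s_x=c_1-vs-(1-s^2)\sigma$ we get
\begin{equation}\label{ode}
s_x^2=(c_1-vs)^2+(1-s^2)(1-s^2+2c_2s-2\mc E).
\end{equation}
A monic quartic is positive between at most one pair of consecutive
zeros. Thus \eqref{ode} has at most one non-constant periodic analytic
solution, up to translations. Finally $s$ and $c_1,v$ determine $\sigma$.

We next compute $\alpha$ on the gap. Since
$w_+-w_-=2\sqrt R/(\kappa-\mu)$ is Herglotz, $\mu\in[e_1,e_2]$. The
$(1,2)$ entry of $Q_x=[\sU,Q]$ at $\kappa=\mu$ gives
$\mu_x=Q_{11}(\mu)$. Hence $\mu_x^2=R(\mu)$, and $s$ is a function of
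$(\mu,\mu_x)$. So $\mu$ has least period $L$, and its law has density
$2/(L|\sqrt R|)$ on the gap. By \eqref{ry}, the identity
$\<\partial_x\log(y_+-y_-)\>=0$ reads $\<w_++w_-\>=-2\kappa$. Therefore
\[
p=\tfrac12\<w_+-w_-\>=\sqrt R\,\<(\kappa-\mu)^{-1}\>,
\]
and $\alpha=2\pi/L$ on the gap. By Lemma~\ref{l:sign}(a),
$0\le\alpha\le2\pi/L$ everywhere.

Since $\mc M=0$, Proposition~\ref{p:tr} gives
\begin{equation}\label{bal}
\int_{e_1}^{e_2}\frac{\gamma}{1-\xi^2}\,d\xi=0 .
\end{equation}
By Lemma~\ref{l:sign}(c), $\gamma$ is first negative and then positive
on the gap. In both cases $n=0,1$, let $\Gamma$ be the primitive of
$\gamma/(1-\xi^2)$ on $(-1,1)$ which vanishes on the bands. It is
nonpositive on the gap and positive outside the hull. We conclude that
\begin{equation}\label{EL}
0\le\alpha\le\frac{2\pi}L,\qquad
\alpha=0\ \text{ where }\Gamma>0,\qquad
\alpha=\frac{2\pi}L\ \text{ where }\Gamma<0 .
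\end{equation}

Consider a second primitive critical wave, whose data carry a tilde, and
let $H=(p-\tilde p)/(1-\kappa^2)$. By \eqref{pm1} and Lemma~\ref{l:p},
$H=O(|\kappa\mp1|^{-1/2})$ at $\pm1$ and $H=O(\kappa^{-2})$ at infinity.
Its primitive $Y$ vanishing at infinity is continuous on the closed half
plane. On $\bb R$, $\Im H$ is supported in $[-1,1]$ and has integral
zero. On $(-1,1)$, $\Re Y$ differs from $\Gamma-\tilde\Gamma$ by a
constant. Green's formula yields
\[
\iint_{\bb H}|H|^2=\int_{\bb R}\Re Y\,\Im H\,d\xi
=\int_{-1}^1\frac{(\Gamma-\tilde\Gamma)(\alpha-\tilde\alpha)}{1-\xi^2}\,d\xi .
\]
The last integrand is nonpositive by \eqref{EL}. So $p=\tilde p$. Since
$\Delta=\cosh(Lp/2)$, we get $R=\tilde R$, and the two waves coincide.
\end{proof}

\begin{proof}[Proof of {\rm (iii)}]
The first assertion is \eqref{ode}. As $|a|\le b$, we must show that
$v=0$ if and only if $a=0$. If $a=0$, the second map in \eqref{sym}
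preserves $a,b$ and reverses the velocity. So $v=0$ by (ii).

Conversely, let $v=0$ and $c=(e_1+e_2)/2$. By \eqref{v}, the reflection
$\kappa\mapsto2c-\kappa$ sends $[e_0,e_1]$ to $[e_2,e_3+4c]$. Extend
$\Re p$ to $\bb C$ by conjugation symmetry. It is continuous, harmonic
off the bands, and equal to $\Re\kappa+O(1)$. Hence
$u(\kappa)=\Re p(\kappa)+\Re p(2c-\kappa)$ is bounded, and harmonic off
the bands and their reflections.

Suppose that $c>0$. By Lemma~\ref{l:sign}(a), $u$ is nonnegative and not
identically zero on the bands and their reflections. By the maximum
principle $u>0$ on the gap, that is, $\gamma(c+\xi)+\gamma(c-\xi)>0$ for
$0\le\xi<e_2-c$. In particular $\gamma(c)>0$, and so $\gamma>0$ on
$[c,e_2)$. The weight in \eqref{bal} is larger at $c+\xi$ than at
$c-\xi$. The integral in \eqref{bal} is then positive, a contradiction.
The case $c<0$ is symmetric. So $c=0$, the bands are symmetric, and
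$u\equiv0$. By \eqref{pm1}, $0=u(1)=-2a$.
\end{proof}

\section{Optimal paths on a long time interval}\label{s:opt}

In this Section we solve the problem dual to the one defining $\Phi$.
For $\theta\in\bb R$ the \emph{gain} of a path in $\mf A_T$ is
\begin{equation}\label{G}
\begin{aligned}
\mc G_T&=(\theta-E)\iint j-I^E_T
=\iint\big[\theta j-\tfrac12E^2\chi(\rho)\big]-I_T^0\\
&=\tfrac12(\theta^2-E^2)\iint\chi(\rho)-I^\theta_T ,
\end{aligned}
\end{equation}
with integrals over $[0,T]\times\bb T$. The supremum $\Lambda_T(\theta)$
of $\mc G_T$ over $\mf A_T$ is convex in $\theta$. It is subadditive in
$T$ and of order $T$. Hence
\[
\Lambda(\theta)=\lim_{T\to\infty}\Lambda_T(\theta)/T
=\inf_{T>0}\Lambda_T(\theta)/T
\]
exists and is finite and convex. A sequence of paths
$(\rho^n,j^n)\in\mf A_{T_n}$ is \emph{optimal} if $T_n\to\infty$ and
$\mc G_{T_n}(\rho^n,j^n)/T_n\to\Lambda(\theta)$.

The gain per unit time of a traveling wave is at most $\Lambda(\theta)$.
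With $j=J+v(\varrho-m)$, it equals
\begin{equation}\label{gw}
(\theta-E)J-\mc C_J(\varrho,v)=\int_{\bb T}\Big\{
\frac{\theta^2-E^2}2\chi(\varrho)-\frac{[j-\theta\chi(\varrho)]^2}{2\chi(\varrho)}
-\frac{(\varrho')^2}{8\chi(\varrho)}\Big\}dx ,
\end{equation}
because the terms linear in $\varrho'$ are derivatives.

\begin{proposition}\label{p:dual}
For each $\theta$ there is a traveling wave $(\varrho,v,J(\theta))$,
with orbit $\mc O$, whose gain per unit time is $\Lambda(\theta)$ and
such that every optimal sequence satisfies
\begin{equation}\label{stab}
\frac1{T_n}\iint j^n\to J(\theta),\qquad
\frac1{T_n}D_{T_n}(\rho^n,\mc O)\to0 .
\end{equation}
If $(E^2-\theta^2)\chi(m)\le\pi^2$, then $\varrho\equiv m$ and
$J(\theta)=\theta\chi(m)$. Otherwise $\varrho$ has least period $1$,
$(\varrho')^2$ is a quartic polynomial in $\varrho$, and $v=0$ if and
only if $\theta(1-2m)=0$.
\end{proposition}

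The main case is $|\theta|<E$. We then set $a=\theta/E$ and $b=1-2m$.
The next Lemma replaces an arbitrary path by a better one which is
regular, uniformly in $T$.

\begin{lemma}\label{l:kro}
Let $|\theta|<E$ and $T>2$. Let $(\bar\rho,\bar\jmath)\in\mf A_T$ have
finite gain, and set $\bar s=1-2\bar\rho$. There are weak solutions
$s,\sigma:[0,T]\times\bb T\to[-1,1]$ of
\begin{equation}\label{fb}
\begin{aligned}
\sigma_t&=-\tfrac12\sigma_{xx}+\tfrac E2[(1-\sigma^2)\bar s]_x,&\sigma(T)&=a,\\
s_t&=\tfrac12s_{xx}+\tfrac E2[(1-s^2)\sigma]_x,& s(0)&=\bar s(0).
\end{aligned}
\end{equation}
On $[1,T-1]\times\bb T$ they are H\"older continuous and bounded away
from $\pm1$, with constants depending only on $E,a,b$. If $F=E\sigma$,
$\rho=(1-s)/2$ and $j=-\frac12\rho_x+\chi(\rho)F$, then
$(\rho,j)\in\mf A_T$ and
\begin{equation}\label{imp}
\mc G_T(\rho,j)-\mc G_T(\bar\rho,\bar\jmath)
=I^F_T(\bar\rho,\bar\jmath)+\frac12\iint(E^2-F^2)(\rho-\bar\rho)^2 .
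\end{equation}
\end{lemma}

\begin{proof}
We solve first for $\sigma$, reversing time, and then for $s$. Both
equations have the form $u_t=\frac12u_{xx}+[c(t,x)(1-u^2)]_x$, with
$|c|\le E/2$ and $|u(0)|\le1$. Replace $1-u^2$ by its positive part.
Duhamel's formula and a contraction argument give a bounded solution
with $u_x\in L^2$. The functions $q=1\pm u$ solve linear equations
$q_t=\frac12q_{xx}+(c_\pm q)_x$ with $|c_\pm|\le E$. By Aronson's bounds
\cite{aro}, the fundamental solution of such an equation on $\bb T$ is
positive, and at time lag $1$ it is bounded below by a positive constant
depending only on $E$. Hence $|u|\le1$. The integral of $u$ is conserved
and equals $a$ or $b$, so $1\pm u$ are bounded below for $t\ge1$. The
H\"older bound follows from Duhamel's formula on unit time intervals.

Let $P$ solve $P_t+\frac12P_{xx}=\frac12(E^2-F^2)\bar s$ with $P(T)=0$.
Then $P_t,P_{xx}\in L^2$ and $P_x=F-\theta$. For any
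$(\hat\rho,\hat\jmath)\in\mf A_T$, expand the square in $I^F_T$ and
integrate by parts using the continuity equation. This gives
\begin{align*}
(\mc G_T+I^F_T)(\hat\rho,\hat\jmath)
&=-\iint\Big\{P_x\big(\hat\jmath+\tfrac12\hat\rho_x\big)
+\tfrac12(E^2-F^2)\chi(\hat\rho)\Big\}\\
&=\int_{\bb T}P(0)\hat\rho(0)\,dx
+\frac12\iint(E^2-F^2)\big[(\hat\rho-\bar\rho)^2-\bar\rho^2\big],
\end{align*}
provided the gain is finite. Apply this to both paths, and note that
$I^F_T(\rho,j)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:dual}]
Let first $|\theta|\ge E$. By the last expression in \eqref{G} and the
concavity of $\chi$, the constant path $(m,\theta\chi(m))$ has maximal
gain, and optimal sequences satisfy $I^\theta_{T_n}=o(T_n)$. Let
$q=j+\frac12\rho_x-\theta\chi(\rho)$, so that
$\iint q^2\le I^\theta_T/2$. Testing the continuity equation against
$\rho$ gives $\iint\rho_x^2\le2+4\iint q^2$. Now \eqref{stab} follows
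from Poincar\'e's inequality.

Let now $|\theta|<E$, and let $(\bar\rho^n,\bar\jmath^n)$ be an optimal
sequence.

\smallskip\noindent\emph{Step 1: stationary limits.}
Apply Lemma~\ref{l:kro} to obtain $(s^n,\sigma^n)$, $F^n$ and
$(\rho^n,j^n)$. By \eqref{imp} the new sequence is optimal, and both
terms on the right of \eqref{imp} are $o(T_n)$. Hence
\begin{equation}\label{close}
\iint(\rho^n-\bar\rho^n)^2=o(T_n),\qquad\iint(j^n-\bar\jmath^n)=o(T_n).
\end{equation}
So it is enough to prove \eqref{stab} for the new sequence.

Extend $(s^n,\sigma^n)$ from $[1,T_n-1]$ to all times by constants in
$t$, and translate it by a uniform point of $[0,T_n]\times\bb T$. The
resulting laws are tight for locally uniform convergence. Let
$\mathsf P$ be a limit point. It is translation invariant. By
\eqref{close} it is carried by weak solutions of the equations
\eqref{fb}, with $\bar s=s$, on $\bb R\times\bb T$. These solutions are
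uniformly H\"older continuous, bounded away from $\pm1$, and have
spatial means $b$ and $a$. By repeated use of the interior Schauder
estimates for the heat equation, they are smooth, with uniform bounds on
all derivatives. In the variables $(E^2t/2,Ex)$ the ergodic components
of $\mathsf P$ are ergodic solutions of \eqref{sys} with $L=E$, and
$j=(E/4)j^s$.

The gain of $(\rho^n,j^n)$ is the integral of the continuous function
$\chi(\rho)(\theta F-\frac12F^2-\frac12E^2)$ of $(s^n,\sigma^n)$. The
mean gain per unit time of $\mathsf P$ is thus $\Lambda(\theta)$. No
stationary law on paths has a larger one, by the definition of
$\Lambda$. So almost every ergodic component has mean gain
$\Lambda(\theta)$. Fix such a component.

\smallskip\noindent\emph{Step 2: the component is critical.}
Evaluate the pair $(\rho,(1+\epsilon_1)j+\epsilon_2\rho)$ at
$((1+\epsilon_1)t,x-\epsilon_2t)$. This is a stationary random path
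which solves the continuity equation. Its mean gain is maximal at
$\epsilon_1=\epsilon_2=0$. Since $(j+\frac12\rho_x)/\chi(\rho)=F$,
differentiation gives
\[
\<(\theta-F)j\>=\<(\theta-F)\rho\>=0 .
\]
That is, $\mc A=\mc M=0$. By Theorem~\ref{t:rig}(i) the component is a
wave. Then $j-v\rho$ is constant, with $v$ the velocity in the original
variables. So $(\rho,j)$ is a traveling wave $(\varrho,v,J)$ which
maximizes \eqref{gw}.

\smallskip\noindent\emph{Step 3: the wave is primitive.}
If $\varrho$ had least period $1/k$ with $k\ge2$, the profile
$\varrho(x/k)$ would make \eqref{gw} strictly larger. Suppose instead
that the wave is constant, so that $j=\theta\chi(m)$. As in \cite{bd2},
compare it with $\varrho=m+\epsilon\cos2\pi x$, $v=\theta\chi'(m)$,
$J=\theta\chi(m)$. This changes \eqref{gw} by
\[
\frac{\epsilon^2}4\Big[E^2-\theta^2-\frac{\pi^2}{\chi(m)}\Big]+O(\epsilon^3).
\]
Hence $(E^2-\theta^2)\chi(m)\le\pi^2$, which is the inequality
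$(1-a^2)(1-b^2)\le(2\pi/L)^2$.

\smallskip
By Theorem~\ref{t:rig}(ii), almost all components of all limit points,
for all optimal sequences, are one and the same wave. Since
$\iint j^n=\iint\chi(\rho^n)F^n$, this proves \eqref{stab}. The constant
solution is always critical, and it is primitive exactly when
$(E^2-\theta^2)\chi(m)\le\pi^2$. The remaining assertions therefore
follow from Theorem~\ref{t:rig}(ii) and (iii).
\end{proof}

\section{Dynamical phase transition and large deviations}

\subsection{The phase diagram}

\begin{proof}[Proof of Theorem \ref{t:var}]
By \eqref{gw}, $J(\theta)$ is a subgradient of $\Lambda$ at $\theta$. In
particular it is locally bounded. If $\theta_n\to\theta$, the waves
associated with $\theta_n$, run for a time $n$, form an optimal sequence
for $\theta$. So $J(\theta_n)\to J(\theta)$ by \eqref{stab}. Hence
$\Lambda$ is $C^1$ and $\Lambda'=J(\cdot)$.

The map $J(\cdot)$ is onto $\bb R$, since $J(\theta)=\theta\chi(m)$ for
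$|\theta|\ge E$. Differentiating \eqref{gw} in $J$ and $v$, we see that
any maximizing wave satisfies
\begin{equation}\label{th}
\theta=\int_{\bb T}\frac j{\chi(\varrho)}\,dx,\qquad
\theta J=\int_{\bb T}\frac{j^2}{\chi(\varrho)}\,dx .
\end{equation}
If $J(\theta_1)=J(\theta_2)$, then $\Lambda$ is affine between these
points and one wave is maximizing for both. So $\theta_1=\theta_2$ by
\eqref{th}. Thus $\Lambda'$ is an increasing homeomorphism of $\bb R$.
Also by \eqref{th}, $J(\theta)=0$ if and only if $\theta=0$.

Fix $J$ and let $\theta$ solve $J(\theta)=J$. By \eqref{gw} the wave of
Proposition~\ref{p:dual} minimizes $\mc C_J$, and
\begin{equation}\label{leg}
\Psi(J)=(\theta-E)J-\Lambda(\theta)
=\sup_{\lambda\in\bb R}\{\lambda J-\Lambda(E+\lambda)\}.
\end{equation}
Hence $\Psi$ is strictly convex and $C^1$. Any other minimizer of
$\mc C_J$ gives an optimal sequence, so it has the same orbit by
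\eqref{stab}. This proves (i). The set
$\{\theta:(E^2-\theta^2)\chi(m)\le\pi^2\}$ is mapped by $J(\cdot)$ onto
the set where \eqref{thr} fails. This proves (ii).

If $U(J)=\Psi(J)$, there is an optimal sequence of time independent
paths. By \eqref{stab}, $\mc O_J$ then contains a time independent
function. So $\varrho_J$ is constant or $v_J=0$. Conversely, in these
two cases $U(J)=\Psi(J)$. With Proposition~\ref{p:dual}, this proves
(iii) for $\Psi$ in place of $\Phi$.

It remains to show that $\Phi=\Psi$. Every path in the definition of
$\Phi(J)$ has $I^E_T\ge(\theta-E)JT-\Lambda_T(\theta)$, which gives the
lower bound by \eqref{leg}. For the upper bound, interpolate linearly
from $\varrho_0$ to $\varrho_J$ in unit time, follow the wave until time
$T-1$, and interpolate back to $\varrho_0$. In both interpolations
choose the current with spatial mean $J$. This path is admissible and
costs $T\Psi(J)+O(1)$.
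\end{proof}

\subsection{The particle system}

We use two known facts about the symmetric process, whose law and
expectation we denote by $\bb P^{N,0}_\eta$ and $\bb E^{N,0}_\eta$. In
both, $T$ is fixed.

\smallskip\noindent(a) \emph{Hydrodynamic large deviations}
\cite[Theorem 2.2 and \S\S3.2--3.3]{src}. Consider $(\pi^N,W^N)$ in
$D([0,T];\mc F\times\bb R)$. Assign the cost $I^0_T(\rho,j)$ to the
trajectory $(\rho(t),\int_0^t\int_{\bb T}j)$ if $(\rho,j)\in\mf A_T$,
and the cost $+\infty$ to all other trajectories. The large deviation
upper bound with speed $N$ holds for any initial configurations
$\eta^N\in\Sigma_N$. If their empirical densities converge to a profile,
the lower bound holds for the paths starting from that profile.

The tightness argument of \cite{src} is completed in \cite{bgl} for a
negative Sobolev topology on currents. This suffices here, since we only
test the current against the constant $1$. The condition
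$\rho_x\in L^2$ follows from finite cost, by the energy estimate used
for $|\theta|\ge E$ above.

\smallskip\noindent(b) \emph{Super-exponential estimate}
\cite{kov}, \cite[Theorem 3.2]{src}. Let
\[
B_T^N=\int_0^T\frac1N\sum_i\eta_t(i)[1-\eta_t(i+1)]\,dt,
\]
and let $\rho^\epsilon$ be the spatial average of $\rho$ over intervals
of length $2\epsilon$. For each $\delta>0$,
\[
\lim_{\epsilon\to0}\varlimsup_{N\to\infty}\frac1N\log\max_\eta
\bb P^{N,0}_\eta\Big[\,\Big|B^N_T-\iint\chi(\pi^{N,\epsilon})\Big|>\delta\Big]
=-\infty .
\]

Fix $\theta=E+\lambda$ and let $\mc O$ be the orbit in
Proposition~\ref{p:dual}. For $\zeta\in[0,1]$ set
\[
Z^\zeta_{N,T}(\eta)=\bb E^N_\eta
\exp\big\{N\lambda W^N_T+N\zeta D_T(\pi^N,\mc O)\big\}.
\]

\begin{lemma}\label{l:mgf}
We have
\begin{align*}
\varliminf_{N,T\to\infty}\frac1{NT}\log\min_\eta Z^0_{N,T}(\eta)
&\ge\Lambda(\theta),\\
\varlimsup_{N,T\to\infty}\frac1{NT}\log\max_\eta Z^\zeta_{N,T}(\eta)
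&\le\Lambda^\zeta ,
\end{align*}
where $\Lambda^0=\Lambda(\theta)$ and
$\Lambda^\zeta=\Lambda(\theta)+o(\zeta)$ as $\zeta\downarrow0$.
\end{lemma}

\begin{proof}
Let
$\Lambda^\zeta=\varlimsup_TT^{-1}\sup_{\mf A_T}(\mc G_T+\zeta D_T)$,
which is at least $\Lambda(\theta)$. Suppose that
$\Lambda^{\zeta_n}>\Lambda(\theta)+c\zeta_n$ for some $c>0$ and
$\zeta_n\downarrow0$. Choose $T_n\to\infty$ with
$\Lambda_{T_n}/T_n\le\Lambda+\zeta_n^2$, and paths with
$\mc G_{T_n}+\zeta_nD_{T_n}\ge T_n(\Lambda+c\zeta_n)$. They form an
optimal sequence with $D_{T_n}/T_n\ge c-\zeta_n$, contrary to
\eqref{stab}. So $\Lambda^\zeta=\Lambda(\theta)+o(\zeta)$.

On a ring, the numbers of allowed jumps to the right and to the left are
equal. Hence, on $[0,T]$,
\[
\frac{d\bb P^N_\eta}{d\bb P^{N,0}_\eta}
=\exp\big\{NEW^N_T-N^3[\cosh(E/N)-1]B^N_T\big\}.
\]
Using this formula for two values of the field, we get
\begin{equation}\label{rough}
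\big|\log\bb E^N_\eta e^{N\lambda W^N_t}\big|\le C(E,\lambda)\,Nt
\qquad\text{for all }N,t,\eta .
\end{equation}
It also gives
\[
Z^\zeta_{N,T}(\eta)=\bb E^{N,0}_\eta\exp\big\{N\big[\theta W^N_T
-\big(\tfrac12E^2+o(1)\big)B^N_T+\zeta D_T(\pi^N,\mc O)\big]\big\}.
\]

Fix $T=T_0$. By (b) we may replace $B^N_{T_0}$ by
$\iint\chi(\pi^{N,\epsilon})$, letting $\epsilon\to0$ after
$N\to\infty$. The exponent is then a continuous functional, and we apply
(a) and Varadhan's lemma \cite[\S4.3]{dz}. The moment bounds needed in
these two steps are given by \eqref{rough} with $E=0$. By concavity,
$\iint\chi(\rho^\epsilon)\ge\iint\chi(\rho)$. We obtain
\begin{equation}\label{ub}
\varlimsup_{N\to\infty}\frac1N\log\max_\eta Z^\zeta_{N,T_0}(\eta)
\le\sup_{\mf A_{T_0}}(\mc G_{T_0}+\zeta D_{T_0}).
\end{equation}
If $\eta^N$ is associated with the profile of the optimal wave, the
lower bound along that wave gives
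$\varliminf_NN^{-1}\log Z^0_{N,T_0}(\eta^N)\ge T_0\Lambda(\theta)$.

To make this uniform in $\eta$, lift the ordered particle positions to
$\bb Z$, with $X_{k+K_N}=X_k+N$. Couple two initial configurations by
giving the same clocks to particles with the same label. The exclusion
rule preserves the inequalities $X_k-N\le X'_k\le X_k+N$. The two
currents $W^N_t$ thus differ by at most $2$, and
\begin{equation}\label{lb}
\varliminf_{N\to\infty}\frac1N\log\min_\eta Z^0_{N,T_0}(\eta)
\ge T_0\Lambda(\theta)-2|\lambda| .
\end{equation}

For general $T$ let $k=\lfloor T/T_0\rfloor$. By the Markov property,
\eqref{rough} and $\dist\le1$,
\begin{align*}
\max_\eta Z^\zeta_{N,T}&\le e^{CNT_0}
\big(e^{N\zeta}\max_\eta Z^\zeta_{N,T_0}\big)^k,\\
\min_\eta Z^0_{N,T}&\ge e^{-CNT_0}\big(\min_\eta Z^0_{N,T_0}\big)^k .
\end{align*}
Let $N,T\to\infty$, use \eqref{ub} and \eqref{lb}, and then let
$T_0\to\infty$.
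\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ldp}]
By Lemma~\ref{l:mgf},
$(NT)^{-1}\log\bb E^N_\eta e^{N\lambda W^N_T}\to\Lambda(E+\lambda)$ for
every $\lambda$, along any sequence $(N,T,\eta)$ with $N,T\to\infty$.
The limit is finite and differentiable. The G\"artner--Ellis theorem
\cite[Theorem 2.3.6]{dz} and \eqref{leg} conclude the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cond}]
Choose $\theta=E+\lambda$ with $J(\theta)=J$, so that $\mc O=\mc O_J$.
Choose $\zeta>0$ with $\Lambda^\zeta\le\Lambda(\theta)+\zeta\epsilon/2$.
By Chebyshev's inequality, Lemma~\ref{l:mgf} and \eqref{leg}, the
probability that both $D_T(\pi^N,\mc O_J)>\epsilon T$ and
$|W^N_T/T-J|<\delta$ is at most
\[
\exp\big\{-NT\,[\Psi(J)+\zeta\epsilon/2-|\lambda|\delta-o(1)]\big\}.
\]
By Theorem~\ref{t:ldp}, the conditioning event has probability at least
$\exp\{-NT[\Psi(J)+o(1)]\}$. Both bounds are uniform in $\eta$. The
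result follows for every $\delta$ with $|\lambda|\delta<\zeta\epsilon/2$.
\end{proof}

\end{document}
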